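\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\rkp}{\mathrm{rk}_+}
\newcommand{\crk}{\mathrm{cr}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\title{Small LP Relaxations of Perfect Matching\\ Have Infinite Integrality Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The perfect matching polytope has no small extended formulation, and min-cost perfect matching has no small linear programming (LP) relaxation with constant integrality gap. These results leave room for a small relaxation whose gap is huge but finite. Such a relaxation would still decide whether a graph has a perfect matching.

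We show that none exists. For some constant $c>0$, every LP relaxation of perfect matching on $n$ vertices with at most $2^{n^c}$ inequalities has \emph{infinite} integrality gap. The relaxation may use extra variables and arbitrary real coefficients. We also show that the product of size and gap is always $2^{\Omega(n)}$.

The proof turns a relaxation of finite gap into an approximate monotone span program, and then rules out such programs by a dimension count. The same count shows that the monotone span program size of perfect matching is $2^{\Theta(n)}$ over every field of characteristic other than two. The best earlier lower bound that we know of is quasi-polynomial.
\end{abstract}

\section{Introduction}

A monotone Boolean function $f$ defines a covering problem: given nonnegative costs, find a cheapest $x\in f^{-1}(1)$. Each rejected input $a$ gives a valid \emph{cover inequality} $\sum_{i:a_i=0}x_i\ge1$. A relaxation with integrality gap at most $1/\alpha$ must imply all the weakened inequalities
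\begin{equation}\label{eq:cover}
\sum_{i:a_i=0}x_i\ge\alpha\qquad(a\in f^{-1}(0)).
\end{equation}
Bazzi, Fiorini, Huang and Svensson~\cite{BFHS} obtained a small relaxation of min-knapsack from two ingredients: shallow monotone circuits for $f$, and a slight weakening of the capacitated cover inequalities. They called for a better understanding of this link between circuits and extended formulations.

We study how much can be gained when the weakening is unlimited, so that $\alpha$ may be any positive number. An LP that implies~\eqref{eq:cover} for some $\alpha>0$ still computes $f$: set the variables outside the input to zero and test feasibility. Our subject is perfect matching in general graphs. It is solvable in polynomial time~\cite{Edmonds}, and it has been a main test case both for monotone circuits and for extended formulations.

\paragraph{State of the Art.}
Let $n$ be even. If $U$ is an odd set of vertices of $K_n$, every perfect matching $M$ meets the cut $\delta(U)$. The corresponding inequalities~\eqref{eq:cover} have the slack matrix
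\[
S^\alpha(U,M):=|\delta(U)\cap M|-\alpha .
\]
Answering a question of Yannakakis~\cite{Yannakakis}, Rothvoss~\cite{Rothvoss} proved that $S^1$ has nonnegative rank $2^{\Omega(n)}$. Braun and Pokutta~\cite{BP} extended this to every fixed $\alpha\in(0,1)$. A recent preprint of OpenAI~\cite{OpenAI} gives the same bound for positive semidefinite rank, again for fixed $\alpha$.

Arbitrary $\alpha>0$ poses a different problem. The matrix $S^0$ has nonnegative rank at most $\binom n2$, so no argument that is stable under small perturbations can handle all $\alpha$. Moreover, LPs with finite gap are a strong model of computation. They were studied by Oliveira and Pudl\'ak~\cite{OP} as monotone linear programming gates and by Hrube\v{s}~\cite{Hrubes20} as monotone separating systems. They simulate monotone circuits of any depth and real monotone span programs. They also solve bipartite matching, which is hard for monotone circuits~\cite{Razborov85,CGRSS}.

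A lower bound for general matching in this model must therefore contain a circuit lower bound and a span program lower bound. For circuits, a bound of $2^{n^{\Omega(1)}}$ was obtained only in 2025, by Cavalar \emph{et al.}~\cite{CGRSS}. For span programs, the best bound we know of is $n^{\Omega(\log n)}$, which is inherited from directed connectivity~\cite{RPRC,PR}.

\paragraph{Main Result.}
We prove a lower bound that does not depend on $\alpha$.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that, for all large even $n$, every LP relaxation of min-cost perfect matching on $K_n$ of size at most $2^{n^c}$ has infinite integrality gap. More precisely, for some odd set $U$ the relaxation contains a point $x$ with $x(\delta(U))\le0$.
\end{theorem}

If the relaxation includes $x\ge0$, it thus accepts a graph made of two disjoint odd cliques. The algebraic part of the proof also determines the span program complexity of matching.

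\begin{theorem}\label{thm:span}
Over a field of characteristic other than two, every monotone span program that accepts all perfect matchings of $K_n$ and rejects all graphs $K_n-\delta(U)$ with $|U|$ odd has size $2^{\Omega(n)}$.
\end{theorem}

This is optimal, since splitting the vertex set in halves recursively gives a monotone formula of size $2^{O(n)}$. The condition on the field is necessary: in characteristic two, the span program for odd factors~\cite{BGW} separates the two families with size $\binom n2$.

The constant $c$ in Theorem~\ref{thm:main} is small. For gaps up to exponential we obtain the optimal exponent.

\begin{theorem}\label{thm:tradeoff}
If an LP relaxation of min-cost perfect matching on $K_n$ has size $r$ and integrality gap $\rho$, then $(r+1)\rho\ge2^{\Omega(n)}$.
\end{theorem}

\paragraph{From Extended Formulations to Span Programs.}
Each edge $e$ defines a Karchmer--Wigderson rectangle $R_e=\{(U,M):e\in\delta(U)\cap M\}$. A span program writes the all-ones matrix $J$ as a short sum of rank-one matrices, each supported in some $R_e$. An LP of finite gap does the same for a matrix $J+S$, where $S=S^\alpha/\alpha$ has small nonnegative rank but may have enormous entries.

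We remove $S$ by passing to a polynomially smaller graph and discarding terms supported in the rectangles $R_e$. Every estimate along the way compares a term with its own magnitude, so $\alpha$ never enters. What remains is a span program for a matrix exponentially close to $J$.

\paragraph{Related Works.}
The connection between Karchmer--Wigderson games and nonnegative rank is due to Hrube\v{s}~\cite{Hrubes12} and was used by G\"o\"os, Jain and Watson~\cite{GJW}. Exponential span program bounds are known for functions built by composition with a gadget~\cite{RPRC,PR,GKRS}. We know of no reduction from those functions to matching. Recent preprints on neighbouring questions treat semidefinite relaxations of constraint satisfaction problems~\cite{KL}, Lov\'asz--Schrijver proofs~\cite{Sheshadri}, and the algebraic monotone calculus~\cite{Part}.

We borrow several ideas. Random restrictions that turn nonnegative factors into near-juntas come from Chan \emph{et al.}~\cite{CLRS}. Conjunctions multiplied by functions with decaying coefficients come from Kothari, Meka and Raghavendra~\cite{KMR}. Our reweighting lemma is a scalar version of one by Cohen \emph{et al.}~\cite{Cohen}, and our decision trees are analyzed in the manner of a switching lemma~\cite{Hastad}. The dimension count is an instance of Razborov's rank method~\cite{Razborov90,Gal}, driven by a degree gap as in~\cite{RPRC,PR}. It uses a variant of Grigoriev's pseudo-distribution for parity constraints on an expander~\cite{Grigoriev}.

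\paragraph{Outline.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:main} derives Theorem~\ref{thm:main} from a rank bound. Section~\ref{sec:rank} proves that bound, and with it Theorem~\ref{thm:span}. Section~\ref{sec:tradeoff} proves Theorem~\ref{thm:tradeoff}.

\section{Preliminaries.}\label{sec:prelim}

Complete graphs always have an even number of vertices. Expectations are uniform unless stated otherwise, and logarithms are to base $2$. We write $\cM_n$ for the set of perfect matchings of $K_n$ and $\cU_n$ for the set of odd subsets of $[n]$. An \emph{$n$-matrix} is a matrix indexed by $\cU_n\times\cM_n$. A \emph{matching} $F$ need not be perfect, and $V(F)$ is the set of vertices it covers. There are at most $n^{2d}$ matchings in $K_n$ with at most $d$ edges.

\subsection{Relaxations and Slack Matrices.}

An \emph{LP relaxation of size $r$} of a $0/1$ problem is a polyhedron $Q$ that contains all feasible solutions and is the projection of a system with $r$ inequalities and any number of equations. Its \emph{integrality gap} is the least $\rho$ such that, for every nonnegative cost vector, the infimum over $Q$ is at least $1/\rho$ times the integer optimum. The gap is infinite if there is no such $\rho$.

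The \emph{nonnegative rank} $\rkp(S)$ is the least number of nonnegative rank-one matrices with sum $S$. We use one direction of the factorization theorem, which follows from Farkas' lemma.

\begin{theorem}[\cite{Yannakakis}]\label{thm:fact}
Let $Q$ have size $r$, let $v_1,\dots,v_p\in Q$, and let the inequalities $a_i\cdot x\ge b_i$ be valid for $Q$. Then the matrix $(a_i\cdot v_j-b_i)_{i,j}$ has nonnegative rank at most $r+1$.
\end{theorem}

\subsection{Crossing Rank and Span Programs.}\label{sec:cr}

\begin{definition}
The \emph{crossing rank} $\crk(A)$ of an $n$-matrix $A$ is the least number of rank-one matrices with sum $A$, each supported in some rectangle $R_e$. The entries of these matrices may have any sign.
\end{definition}

Crossing rank is subadditive. For the entrywise product we have
\begin{equation}\label{eq:hadamard}
\crk(A\circ A')\le\crk(A)\,\rk(A').
\end{equation}
In particular, scaling rows or replacing them by zero does not increase crossing rank.

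A \emph{monotone span program} consists of a target vector $t$ and a subspace $V_e$ for each edge $e$. It accepts a graph if $t$ lies in the sum of the subspaces of its edges. Its size is $\sum_e\dim V_e$.

A program as in Theorem~\ref{thm:span} has size at least $\crk(J)$, by the following standard argument~\cite{Gal}. For each $M$, write $t=\sum_e v_{e,M}$ with $v_{e,M}\in V_e$ and $v_{e,M}=0$ for $e\notin M$. For each $U$, take a linear functional $\lambda_U$ with $\lambda_U(t)=1$ that vanishes on $V_e$ for all $e\notin\delta(U)$. The matrix $(\lambda_U(v_{e,M}))_{U,M}$ is supported in $R_e$ and has rank at most $\dim V_e$. These matrices sum to $J$.

\subsection{Polynomials on Matchings and on the Cube.}

For a matching $F$, the \emph{monomial} $x_F(M)$ is $1$ if $F\subseteq M$ and $0$ otherwise. Given a parameter $K\ge1$ and a function $g:\cM_n\to\R$, let
\[
\|g\|:=\min\Big\{\sum_F|g_F|\,K^{|F|}\;:\;g=\sum_F g_Fx_F\Big\}.
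\]
This is a norm, and $\max|g|\le\|g\|$. Since $x_Fx_{F'}$ is $x_{F\cup F'}$ or zero, we have $\|gg'\|\le\|g\|\,\|g'\|$.

For $y:\cM_n\to\R$ and a matching $F$, we write $y(F):=\E[y(M)\mid M\supseteq F]$.

We also need Bonami's hypercontractive inequality; see~\cite[Chapter~9]{ODonnell}. If $f:\{\pm1\}^L\to\R$ has Fourier coefficients $\hat f(I)$ and $1<p\le2$, then
\begin{equation}\label{eq:bonami}
\sum_{I\subseteq[L]}(p-1)^{|I|}\hat f(I)^2\le(\E|f|^p)^{2/p}.
\end{equation}

\section{No Small LP Relaxation for Perfect Matching.}\label{sec:main}

\subsection{Overview.}

Our main technical lemma is the following.

\begin{lemma}\label{lem:main}
There is a constant $c'>0$ such that, for all large even $N$, every nonnegative $N$-matrix $S$ satisfies $\max\{\rkp(S),\crk(J+S)\}>2^{N^{c'}}$.
\end{lemma}

Theorem~\ref{thm:main} follows. For $\alpha\in(0,1]$, the matrix $J+S^\alpha/\alpha$ is $1/\alpha$ times the sum of the indicators of the rectangles $R_e$. Its crossing rank is at most $\binom N2$, so
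\begin{equation}\label{eq:allalpha}
\rkp(S^\alpha)>2^{N^{c'}}\qquad\text{for every }\alpha\in(0,1].
\end{equation}
Suppose that $x(\delta(U))>0$ for all points $x$ of a relaxation $Q$ and all odd sets $U$. A linear function that is bounded below on a polyhedron attains its minimum, and there are finitely many $U$. Hence all inequalities $x(\delta(U))\ge\alpha$ are valid for $Q$, for one $\alpha\in(0,1]$. Theorem~\ref{thm:fact} and~\eqref{eq:allalpha} now bound the size of $Q$.

The same matrix occurs in other problems.

\begin{corollary}
LP relaxations with finite integrality gap have size $2^{N^{\Omega(1)}}$ for minimum odd cut on $N$ vertices, and for the traveling salesman problem with nonnegative costs on $3N$ cities.
\end{corollary}

\begin{proof}
For odd cuts, use the incidence vectors of perfect matchings as costs. The slack matrix is the transpose of $S^\alpha$.

For tours we use the reduction of~\cite{Yannakakis}. Take cities $u_i,v_i,w_i$ for $i\in[N]$, and call the edges $u_iu_j$, $w_iw_j$, $u_iv_i$ and $v_iw_i$ allowed. A tour of allowed edges induces a perfect matching on the cities $u_i$, and every perfect matching arises in this way. For an odd set $U$, give cost $1$ to the edges that are not allowed and to the edges $u_iu_j$ with $ij\in\delta(U)$. Give cost $0$ to the rest. Every tour costs at least $1$, and the slack matrix contains $S^\alpha$.
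\end{proof}

We reduce Lemma~\ref{lem:main} to a rank bound, which is proved in Section~\ref{sec:rank}.

\begin{lemma}\label{lem:rank}
There is a constant $\kappa\in(0,1)$ such that, for all large even $n$:
\begin{enumerate}
\item[(a)] over every field of characteristic other than two, the $n$-matrix $J$ has $\crk(J)\ge2^{\kappa n}$;
\item[(b)] every real $n$-matrix $A$ whose entries are all within $4^{-n}$ of $1$ has $\crk(A)\ge2^{\kappa n}$.
\end{enumerate}
\end{lemma}

The reduction passes from $K_N$ to $K_m$ and then to $K_n$. After the first restriction, each nonnegative factor is a sum of short monomials multiplied by functions close to $1$ in the norm $\|\cdot\|$. In each row $U$ we delete the terms whose monomial meets $\delta(U)$, which costs little crossing rank. The second restriction makes the sum of the remaining terms nearly constant. Finally we divide by that sum, approximately.

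The parameters are
\[
d:=\lfloor\sqrt n\rfloor,\qquad K:=n^{\lceil24/\kappa\rceil},\qquad \ell:=Kn^3,\qquad m:=n+4\ell .
\]
Given $N$, let $n$ be the largest even number with $m^{50}\le N$. For large $N$ we have $N\le m^{51}$ and $d=N^{\Omega(1)}$. The norm $\|\cdot\|$ uses this value of $K$ on both $\cM_m$ and $\cM_n$. Throughout the section, $N$ is sufficiently large.

\subsection{Reweighting and Decay.}

A nonnegative factor may take values on arbitrarily many scales. The first lemma removes the peaks of many functions with one weight.

\begin{lemma}\label{lem:weight}
Let $f_1,\dots,f_q$ be nonnegative functions on a finite set $\Omega$. There is a function $s:\Omega\to[0,1]$ with $\E s\ge1/2$ such that $\max(sf_j)\le2q\,\E[sf_j]$ for all $j$.
\end{lemma}

\begin{proof}
For $\varepsilon>0$, maximize $\E s$ over all $s\in[0,1]^\Omega$ that satisfy
\[
s(\omega)f_j(\omega)\le2q\,(\E[sf_j]+\varepsilon)\qquad\text{for all $j$ and $\omega$}.
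\]
This set is compact and contains $0$. Increasing $s(\omega)$ does not decrease any right-hand side. So if $s(\omega)<1$ at the optimum, some constraint at $\omega$ is tight. By Markov's inequality, the constraint for a given $j$ is tight on at most a $1/(2q)$ fraction of $\Omega$. Hence $s=1$ on at least half of $\Omega$. Take a limit point as $\varepsilon\to0$.
\end{proof}

The conditional averages of a function without high peaks have an expansion whose coefficients are small on average.

\begin{lemma}\label{lem:decay}
Let $N'\ge4m^{48}$, and let $y:\cM_{N'}\to[0,e^m/2]$ satisfy $\E y=1$. There are numbers $p_j>0$ and coefficients $\hat y(H)$, indexed by matchings, such that $\hat y(\emptyset)=1$ and
\[
y(F)=p_{|F|}\sum_{H\subseteq F}\hat y(H)\qquad\text{whenever }|F|\le m .
\]
Moreover, for $1\le j\le m$, a uniformly random matching $H$ with $j$ edges has $\E|\hat y(H)|\le m^{-10j}$.
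\end{lemma}

\begin{proof}
Put $L:=m^{24}$. Let $p_j$ be the probability that $j$ independent uniform edges are pairwise disjoint. Two such edges meet with probability at most $4/N'$, so $p_j\ge1/2$ for $j\le L$. Define
\[
\hat y(H):=\sum_{F\subseteq H}(-1)^{|H\setminus F|}\,y(F)/p_{|F|}.
\]
The stated identity is M\"obius inversion.

To bound the coefficients, draw $M$ with density $y$ and list $L$ distinct edges of $M$ at random. Let $Y$ be the density of this list with respect to $L$ independent uniform edges. The marginal density of any $j$ entries is $y(F)/p_j$ if they form a matching $F$ with $j$ edges, and is zero otherwise. In particular, $\E Y=1$ and $Y\le e^m$.

Draw $2L$ independent uniform edges $\omega_i^+,\omega_i^-$, and put $f(\sigma):=Y(\omega_1^{\sigma_1},\dots,\omega_L^{\sigma_L})$ for $\sigma\in\{\pm1\}^L$. Let $I\subseteq[L]$ have size $j$. Condition on the edges $\omega_i^+$ with $i\in I$, and suppose that they are disjoint and form the matching $H$. By the description of the marginals, the conditional expectation of $2^j\hat f(I)$ is $\hat y(H)$. Therefore
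\[
p_j\,\E|\hat y(H)|\le2^j\,\E_\omega|\hat f(I)| .
\]
Average this over $I$. By Cauchy--Schwarz and~\eqref{eq:bonami} with $p=1+1/m$,
\[
\E_I|\hat f(I)|\le m^{j/2}\binom Lj^{-1/2}(\E_\sigma f^p)^{1/p}\le m^{-11j}(\E_\sigma f^p)^{1/p},
\]
where we used $\binom Lj\ge(L/m)^j$. By Jensen's inequality, $\E_\omega(\E_\sigma f^p)^{1/p}\le(\E Y^p)^{1/p}\le e$. Thus $\E|\hat y(H)|\le2e\,(2m^{-11})^j\le m^{-10j}$.
\end{proof}

Call a nonempty matching $H$ \emph{heavy for $y$} if $|\hat y(H)|>m^{-4|H|}$. By Markov's inequality, a uniformly random matching with $j\le m$ edges is heavy with probability at most $m^{-6j}$.

\subsection{The First Restriction.}

\begin{lemma}\label{lem:first}
Let $S$ be a nonnegative $N$-matrix with $\rkp(S)\le2^d$ and $\crk(J+S)\le2^d$. Then there is an $m$-matrix
\begin{equation}\label{eq:form}
A(U,M)=\sum_i a_i(U)\,x_{F_i}(M)\,(1+g_i(M))
\end{equation}
with the following properties:
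\begin{enumerate}
\item[(i)] $\crk(A)\le m^{3d}$;
\item[(ii)] $a_i\ge0$, $|F_i|\le d$ and $\|g_i\|\le1/m$ for all $i$;
\item[(iii)] $a_i(U)=0$ whenever $F_i$ meets $\delta(U)$;
\item[(iv)] $\sum_ia_i(U)>0$ for all $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $(J+S)(U,M)=\sum_{j=0}^r u_j(U)v_j(M)$ with nonnegative factors, $u_0=v_0=1$ and $r\le2^d$. Apply Lemma~\ref{lem:weight} to all functions $v_jx_F$ on $\cM_N$ with $|F|\le d$. Their number $q$ is at most $(r+1)N^{2d}\le e^m/4$. Put $y_j:=sv_j$. Since $\E[y_jx_F]\le y_j(F)$, we get
\begin{equation}\label{eq:nopeak}
y_j(M)\le\tfrac12e^m\,y_j(F)\qquad\text{whenever $M\supseteq F$ and $|F|\le d$}.
\end{equation}

\smallskip\noindent\emph{Decision trees.}
Let $\iota:[m]\to[N]$ be a uniformly random injection, and fix $y=y_j$. Suppose that $F$ is a matching in $K_m$ with $|F|\le d$ and $y(\iota F)>0$. On the perfect matchings $M'$ of $[N]\setminus V(\iota F)$, define
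\[
y^F(M'):=y(M'\cup\iota F)/y(\iota F).
\]
By~\eqref{eq:nopeak}, Lemma~\ref{lem:decay} applies to $y^F$.

We grow a tree whose nodes are matchings in $K_m$, starting from $\emptyset$. At a node $F$, we apply the first rule that fits.
\begin{enumerate}
\item If $|F|>d$, stop and declare that the tree \emph{fails}.
\item If $y(\iota F)=0$, make $F$ a leaf.
\item If some matching $H$ on $[m]\setminus V(F)$ has $\iota H$ heavy for $y^F$, choose one and query the partners of its vertices. That is, the children of $F$ are the sets $F\cup D$, where $D$ is a matching on $[m]\setminus V(F)$ that covers $V(H)$ and whose edges all meet $V(H)$. Note that $|D|\le2|H|$.
\item Otherwise, make $F$ a leaf.
\end{enumerate}
A perfect matching that contains an internal node contains exactly one of its children.

If the tree fails, a path to a failing node gives a sequence $H_1,D_1,\dots,H_t,D_t$ with $w:=\sum_i|H_i|>d/2$. There are at most $2^wm^{4w}$ possible sequences for a given $w$: choose the sizes $|H_i|$, then the edges of the $H_i$, then the partners of their endpoints.

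Fix one sequence, and expose $\iota$ on $V(D_1),V(D_2),\dots$ in turn. Before step $i$, the function $y^{D_1\cup\dots\cup D_{i-1}}$ is determined, and $\iota H_i$ is a uniformly random matching of its size on the unused vertices. So all $\iota H_i$ are heavy with probability at most $m^{-6w}$. The tree therefore fails with probability at most
\[
\sum_{w>d/2}(2/m^2)^w\le2(2/m)^d .
\]
Similarly, the root is a leaf except with probability $\sum_{w\ge1}m^{2w}m^{-6w}=o(1)$. We can thus fix $\iota$ so that none of the $r+1$ trees fails and the tree of $y_0=s$ consists of its root.

Let $F$ be a leaf of the tree of $y$, and let $M\in\cM_m$ contain $F$. If $y(\iota F)=0$, then $y(\iota M)=0$. Otherwise, Lemma~\ref{lem:decay} gives
\[
y(\iota M)=y(\iota F)\,p_{m/2-|F|}\,(1+g(M)),\qquad g:=\sum_{H\ne\emptyset}\widehat{y^F}(\iota H)\,x_H ,
\]
where $H$ ranges over the matchings on $[m]\setminus V(F)$. No $\iota H$ is heavy, and $K\le m$. Hence
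\[
\|g\|\le\sum_{w\ge1}\Big(\binom m2Km^{-4}\Big)^w\le\frac1m .
\]

\smallskip\noindent\emph{The restricted matrix.}
For $U\in\cU_m$ and $M\in\cM_m$, put
\[
A_0(U,M):=\E\big[s(\tilde M)\,(J+S)(\iota U,\tilde M)\;\big|\;\tilde M\supseteq\iota M\big]=\sum_{j=0}^r u_j(\iota U)\,y_j(\iota M).
\]
This operation maps rank-one matrices to matrices of rank at most one. If $\tilde M\supseteq\iota M$, every edge of $\tilde M\cap\delta(\iota U)$ belongs to $\iota M$. So a matrix supported in $R_e$ is mapped to zero or to a matrix supported in $R_{\iota^{-1}e}$. It follows that $\crk(A_0)\le2^d$.

Expanding each $y_j(\iota M)$ over the leaves of its tree puts $A_0$ in the form~\eqref{eq:form}, with property~(ii) and at most $(r+1)m^{2d}$ terms. The term that comes from $y_0$ has $F_i=\emptyset$ and a positive constant coefficient, because $\E s>0$.

Obtain $A$ by setting $a_i(U)$ to zero whenever $F_i$ meets $\delta(U)$. Then (ii)--(iv) hold. For each term, group the affected rows by the first edge $e$ of $F_i$ that lies in $\delta(U)$. On each group we have subtracted a rank-one matrix supported in $R_e$. Hence $\crk(A)\le2^d+d(r+1)m^{2d}\le m^{3d}$.
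\end{proof}

\subsection{The Second Restriction.}

\begin{lemma}\label{lem:second}
Given an $m$-matrix $A$ as in Lemma~\ref{lem:first}, there is an $n$-matrix $A'$ with $\crk(A')\le m^{6d}$ and $\|A'(U,\cdot)-1\|\le1/2$ for all $U\in\cU_n$.
\end{lemma}

\begin{proof}
A \emph{frame} $\theta$ consists of an injection $\lambda:[n]\to[m]$ and a perfect matching $P$ of the other $4\ell$ vertices, divided into parts $P^+$ and $P^-$ of $\ell$ edges each. For $U\in\cU_n$ and $M\in\cM_n$, put
\[
\theta U:=\lambda U\cup V(P^+),\qquad\theta M:=\lambda M\cup P,\qquad A_\theta(U,M):=A(\theta U,\theta M).
\]
The set $\theta U$ is odd and no edge of $P$ crosses it, so $\crk(A_\theta)\le\crk(A)$. The function $M\mapsto x_F(\theta M)$ is a monomial with $|F\setminus P|$ edges if $F\cup P$ is a matching, and is zero otherwise. Thus composition with $\theta$ does not increase $\|\cdot\|$.

Call $\theta$ \emph{good for $U$} if $\|A_\theta(U,\cdot)/Z-1\|\le1/2$ for some $Z>0$. We claim that a uniformly random frame is good for a given $U$ with probability at least $m^{-2d}/2$.

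Condition on $\theta U=\tilde U$. By symmetry, $P$ is then uniform among the matchings with $\ell$ edges inside $\tilde U$, $\ell$ edges inside its complement, and no other edges. Write $a_i=a_i(\tilde U)$, and define
\[
Z:=\sum_{i:\,F_i\subseteq P}a_i,\qquad
Z':=\sum_{\substack{i:\,F_i\not\subseteq P\\F_i\cup P\text{ a matching}}}a_iK^{|F_i\setminus P|}.
\]
By~(ii), $\|A_\theta(U,\cdot)-Z\|\le Z/m+2Z'$. So $\theta$ is good if $Z>8Z'$.

Fix $F=F_i$ with $a_i>0$. By~(iii), each edge of $F$ lies on one side of $\tilde U$. For $H\subseteq F$, let $\pi(H)$ be the probability that $F\cup P$ is a matching and $F\setminus P=H$. Take $e\in H$ and a matching $P$ counted by $\pi(H)$. Add $e$ to $P$, and delete an edge of $P\setminus F$ on the same side as $e$. There are at least $\ell-d$ ways to do so, and each gives a matching counted by $\pi(H\setminus\{e\})$. Each result arises in at most $\binom n2$ ways, since the deleted edge joins two of its $n$ uncovered vertices. By induction,
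\[
\pi(H)\le(n^2/\ell)^{|H|}\,\pi(\emptyset).
\]
As $Kn^2/\ell=1/n$ and $d\le\sqrt n$, we obtain
\[
\E Z'\le\big((1+1/n)^d-1\big)\E Z\le\E Z/16 .
\]

Next, $\pi(\emptyset)\ge m^{-2d}$. Indeed, consider the matchings with no edge in $\delta(\tilde U)$ and as many edges as $F$ on each side. There are at most $m^{2d}$ of them, they are equally likely to lie in $P$, and $P$ always contains one. Put $a:=\sum_ia_i$, which is positive by~(iv). Then $\E[Z-8Z']\ge\E Z/2\ge am^{-2d}/2$, while $Z-8Z'\le a$ always. The claim follows.

Choose $2nm^{2d}$ independent frames. The probability that some $U$ has no good frame among them is at most $2^ne^{-n}<1$. Fix a choice in which every $U$ has one. Let row $U$ of $A'$ be $A_\theta(U,\cdot)/Z$, for a chosen frame $\theta$ that is good for $U$. By subadditivity, $\crk(A')\le2nm^{2d}\cdot m^{3d}\le m^{6d}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
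Since $d=N^{\Omega(1)}$, it is enough to show that $\rkp(S)$ and $\crk(J+S)$ cannot both be at most $2^d$. Suppose that they are, and let $A'$ be given by Lemmas~\ref{lem:first} and~\ref{lem:second}. Write $A'(U,\cdot)=1+g_U$. The reciprocal $1/(1+g_U)=\sum_{j\ge0}(-g_U)^j$ has norm at most $2$.

Put $t:=\lfloor\kappa n/(4\log n)\rfloor$. Then $t\ge\kappa n/(8\log n)$, so $K^t\ge8^n$. Take an expansion of the reciprocal that attains its norm, and let $A''(U,\cdot)$ consist of the terms with at most $t$ edges. It differs from the reciprocal by at most $2K^{-t}$ at each point. Since $|A'|\le3/2$, every entry of $A'\circ A''$ is within $3\cdot8^{-n}\le4^{-n}$ of $1$.

The rank of $A''$ is at most $n^{2t}\le2^{\kappa n/2}$. By~\eqref{eq:hadamard},
\[
\crk(A'\circ A'')\le m^{6d}\,2^{\kappa n/2}=2^{\kappa n/2+O(\sqrt n\log n)}<2^{\kappa n}.
\]
This contradicts Lemma~\ref{lem:rank}(b).
\end{proof}

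\section{The Rank Bound.}\label{sec:rank}

We now prove Lemma~\ref{lem:rank}. By Section~\ref{sec:cr}, part~(a) implies Theorem~\ref{thm:span}.

The vertices are divided into blocks of four. A matching joins a few blocks along an expander and matches every other block internally. To each such matching we attach a function of the cut. These functions are linearly independent, but once they are restricted to the rectangles $R_e$ they all fall into one space of exponentially smaller dimension.

\subsection{A Parity System on an Expander.}

There is a constant $\eta>0$ such that, for every large $h$, some $4$-regular graph $G$ on the nodes $0,\dots,h-1$ has at least $\eta|Y|$ edges leaving each set $Y$ of at most $h/2$ nodes~\cite{Bollobas}. The graph $G$ has $2h$ edges. An edge set $X$ \emph{splits} a node if it contains one, two or three of the edges at that node. With $\beta:=\eta/(8+2\eta)$,
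\begin{equation}\label{eq:split}
X\text{ splits at least }\beta\min\{|X|,2h-|X|\}\text{ nodes.}
\end{equation}
To see this, complement $X$ if necessary so that $|X|\le h$. Let $s$ be the number of split nodes, and let $Y$ be the set of nodes with all four edges in $X$. Then $|Y|\le h/2$. Each edge leaving $Y$ ends at a split node, so $\eta|Y|\le4s$. Finally, $2|X|\le4|Y|+4s$.

Number the edges at each node by $1,2,3,4$. Let $\Sigma$ be the family of the eight even subsets of $[4]$. A \emph{state} is a tuple $z=(z_0,\dots,z_{h-1})$, where $z_0$ is an odd subset of $[4]$ and $z_v\in\Sigma$ for $v\ge1$. Suppose that the edge $e=uv$ has number $i$ at $u$ and number $j$ at $v$. Let $\xi_e(z)$ be $-1$ if exactly one of $i\in z_u$ and $j\in z_v$ holds, and $1$ otherwise. Define
\[
\xi_X:=\prod_{e\in X}\xi_e,\qquad\mu:=\sum_{|X|<h}\xi_X .
\]
The number of states is $8^h$, so averages over states make sense in every characteristic other than two.

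\begin{lemma}\label{lem:mu}
The function $\mu$ has the following properties.
\begin{enumerate}
\item[(a)] $\E\mu=1$.
\item[(b)] For each edge $e$ of $G$, the function $(1-\xi_e)\mu$ is a linear combination of products $\prod_vf_v(z_v)$, each with at least $\beta(h-1)$ factors of mean zero.
\item[(c)] Over the reals, $|\mu|\le4^h$, and $\E[\mu f]\ge0$ for every $f\ge0$ that depends on fewer than $\beta h/2$ nodes.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\xi_X(z)=\prod_v(-1)^{|z_v\cap X_v|}$, where $X_v\subseteq[4]$ lists the edges of $X$ at $v$. If $X$ splits $v$, the factor at $v$ has mean zero: changing the membership in $z_v$ of one element of $X_v$ and one element outside $X_v$ reverses its sign. By~\eqref{eq:split}, every $X$ with $0<|X|<h$ splits a node. This gives~(a).

Part~(b) follows from~\eqref{eq:split} and the identity
\[
(1-\xi_e)\mu=\sum_{|X|=h-1,\ e\notin X}\big(\xi_X-\xi_{X\cup\{e\}}\big).
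\]

For~(c), the bound on $|\mu|$ counts edge sets. Let $f$ depend on a set $I$ of fewer than $\beta h/2$ nodes. The only sets $X$ that contribute to $\E[\mu f]$ are those with $|X|<h$ that split no node outside $I$. By~\eqref{eq:split} they all have $|X|<h/2$, so they form a group under symmetric difference. For each $z$, the map $X\mapsto\xi_X(z)$ is a character of this group, and its sum is nonnegative.
\end{proof}

\subsection{Blocks and Layouts.}\label{sec:layout}

Fix a constant integer $k$ with
\begin{equation}\label{eq:k}
(k/256)^{\beta/6}\ge128 .
\end{equation}
Let $h$ be the largest integer with $4+4k(h-1)\le n$, so that $h=\Theta(n)$. In $K_n$, choose disjoint \emph{blocks} of four vertices, each identified with $[4]$. Node $0$ of $G$ owns one block $B_0$, and every other node owns $k$ blocks. Fix a perfect matching on the leftover vertices.

Let $\cC$ consist of the sets $U$ that meet $B_0$ in an odd set, meet every other block in an even set, and contain no leftover vertex. All these sets are odd, and $|\cC|\le2^{3n/4}$.

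A \emph{layout} chooses one \emph{active} block at each node, and one of the three pairings of each inactive block. The block $B_0$ is always active. A layout defines a perfect matching as follows. Inactive blocks use their pairings, and leftover vertices use the fixed matching. An edge $e=uv$ of $G$ with numbers $i$ and $j$ joins vertex $i$ of the active block at $u$ to vertex $j$ of the active block at $v$.

Given a layout, the intersections of $U\in\cC$ with the active blocks form a state $z$. The matching edge that corresponds to $e$ lies in $\delta(U)$ exactly when $\xi_e(z)=-1$.

\subsection{The Dimension Count.}

\begin{proof}[Proof of Lemma~\ref{lem:rank}]
Write $\mathbf 1_\sigma$ for the indicator of a point $\sigma\in\Sigma$. Define functions on $\Sigma$ by
\[
\phi_\emptyset:=1,\quad\psi_\emptyset:=\tfrac18,\qquad\text{and}\qquad
\phi_\sigma:=\mathbf 1_\sigma-\mathbf 1_\emptyset,\quad\psi_\sigma:=\mathbf 1_\sigma-\tfrac18\quad\text{for }\sigma\ne\emptyset .
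\]
The sum of $\phi_\sigma\psi_{\sigma'}$ over $\Sigma$ is $1$ if $\sigma=\sigma'$ and $0$ otherwise. The seven functions $\phi_\sigma$ with $\sigma\ne\emptyset$ span the functions of mean zero.

A \emph{word} $\tau$ assigns an element $\tau_B\in\Sigma$ to each block $B\ne B_0$. Let $\cT$ be the set of words that assign $\emptyset$ to exactly one block at each node $v\ge1$. Thus
\[
|\cT|=(k\,7^{k-1})^{h-1}.
\]
Each $\tau\in\cT$ gives a layout. The blocks with $\tau_B=\emptyset$ are active. On every inactive block, choose a pairing with no edge leaving $\tau_B$; one exists because $\tau_B$ is even. Let $M_\tau$ be the resulting matching, and let $z_\tau(U)$ be the state of $U$. Define functions on $\cC$ by
\[
P_\tau(U):=\mu(z_\tau(U))\prod_{B\text{ inactive}}\phi_{\tau_B}(U\cap B),\qquad
\Psi_\tau(U):=\frac18\prod_{B\ne B_0}\psi_{\tau_B}(U\cap B).
\]

\smallskip\noindent\emph{Independence.}
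For $\tau,\tau'\in\cT$ we have
\begin{equation}\label{eq:dual}
\sum_{U\in\cC}P_\tau(U)\Psi_{\tau'}(U)=
\begin{cases}1&\text{if }\tau=\tau',\\0&\text{otherwise.}\end{cases}
\end{equation}
Indeed, summing over an inactive block $B$ of $\tau$ gives a factor that is $1$ if $\tau'_B=\tau_B$ and $0$ otherwise. If all these factors are $1$, then $\tau'=\tau$, since $\tau'$ also has an active block at each node. The remaining sum is then $\E\mu=1$.

Let $A=J$ in case~(a), and let $A$ be the given matrix in case~(b). We claim that the functions $A(\cdot,M_\tau)P_\tau$ for $\tau\in\cT$ are linearly independent. Pair them with the functions $\Psi_{\tau'}$. In case~(a), the result is the identity matrix, by~\eqref{eq:dual}. In case~(b), it differs from the identity by a matrix whose absolute row sums are at most
\[
|\cT|\cdot|\cC|\cdot4^h\cdot4^{-n}\le2^{3n/4}\,2^{3n/4}\,2^{n/4}\,4^{-n}<1 .
\]
In both cases the result is invertible, which proves the claim.

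\smallskip\noindent\emph{Restriction to a rectangle.}
Let $W$ be the span of the functions
\[
U\mapsto f(U\cap B_0)\prod_{B\ne B_0}\phi_{\sigma_B}(U\cap B),
\]
where $f$ is arbitrary and the word $\sigma$ satisfies two conditions. It uses $\emptyset$ at most once at each node, and there are at least $\beta h/2$ nodes $v\ge1$ where it does not use $\emptyset$. A node of the latter kind has $7^k$ assignments in place of $k\,7^{k-1}$. By~\eqref{eq:k},
\[
\dim W\le8\cdot2^h\,(7/k)^{\beta h/2}\,|\cT|\le2^{3-h}\,|\cT| .
\]

Let $\chi_e(U)$ be the indicator of $e\in\delta(U)$. We claim that
\begin{equation}\label{eq:inW}
\chi_eP_\tau\in W\qquad\text{for all $\tau\in\cT$ and $e\in M_\tau$}.
\end{equation}
If $e$ joins leftover vertices, then $\chi_e=0$ on $\cC$. If $e$ lies in an inactive block $B$, then $P_\tau$ vanishes unless $U\cap B\in\{\emptyset,\tau_B\}$. The edge $e$ leaves neither of these sets, so $\chi_eP_\tau=0$. Otherwise $e$ corresponds to an edge of $G$, and $\chi_e=(1-\xi_e)/2$. Expand $(1-\xi_e)\mu$ by Lemma~\ref{lem:mu}(b). Each product has factors of mean zero on at least $\beta(h-1)-1\ge\beta h/2$ active blocks other than $B_0$. Expanding its factors in the basis $(\phi_\sigma)$ proves~\eqref{eq:inW}.

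\smallskip\noindent\emph{Counting.}
Write $A(U,M)=\sum_{i=1}^ru_i(U)v_i(M)$ with $r=\crk(A)$, where term $i$ is supported in $R_{e_i}$. On $\cC$,
\[
A(\cdot,M_\tau)P_\tau=\sum_{i:\,e_i\in M_\tau}v_i(M_\tau)\;u_i\,\chi_{e_i}P_\tau\ \in\ u_1W+\dots+u_rW .
\]
This space has dimension at most $r\dim W$ and contains $|\cT|$ independent functions. Hence $r\ge2^{h-3}=2^{\Omega(n)}$.
\end{proof}

\section{Size versus Gap.}\label{sec:tradeoff}

We prove Theorem~\ref{thm:tradeoff} with the layouts of Section~\ref{sec:layout}. An additive error is now affordable, so the restrictions of Section~\ref{sec:main} are not needed.

For a pairing $\pi$ of $[4]$, let $\nu_\pi$ be the distribution on $\Sigma$ that gives mass $1/8$ to each of $\emptyset$ and $[4]$, and mass $3/8$ to each pair of $\pi$. No edge of $\pi$ leaves a set in its support. The average of the three distributions is uniform.

Consider one node $v\ge1$. A \emph{local layout} $b$ chooses its active block and the pairings of its other blocks. For $f:\Sigma^k\to\R$ and $\sigma\in\Sigma$, let $f_b(\sigma)$ be the expectation of $f$ when the active coordinate is $\sigma$ and the others are drawn independently from their distributions $\nu_\pi$.

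\begin{lemma}\label{lem:local}
If $f\ge0$, we can write $f_b(\sigma)=a_{b,*}+a_{b,\sigma}$ with nonnegative numbers that satisfy
\[
\E_b\Big[a_{b,*}^2+\frac k{256}\sum_{\sigma\in\Sigma}a_{b,\sigma}^2\Big]\le2\,\E f^2 .
\]
\end{lemma}

\begin{proof}
For $g:\Sigma\to\R$, let $Tg(\pi)$ be its expectation under $\nu_\pi$. The operator $T$ preserves constants and means. Let $\pi_1,\pi_2$ be the pairs of $\pi$. If $\E g=0$, then
\[
\E(Tg)^2=\Var(Tg)\le\E_\pi\Big(\frac38\big(g(\pi_1)+g(\pi_2)\big)\Big)^2\le\frac3{32}\sum_\sigma g(\sigma)^2=\frac34\,\E g^2 .
\]
Take the orthogonal decomposition $f=\sum_{I\subseteq[k]}f^I$, where $f^I$ depends only on the coordinates in $I$ and has mean zero in each of them. If the active coordinate is $i$, the part of $f_b$ with mean zero in $\sigma$ comes from the terms with $i\in I$. These terms remain orthogonal when $T$ is applied to the other coordinates. Thus
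\[
\E_b\Var(f_b)\le\frac1k\sum_I|I|\,(3/4)^{|I|-1}\,\E(f^I)^2\le\frac2k\,\E f^2 .
\]
Let $a_{b,*}:=\min f_b$ and $a_{b,\sigma}:=f_b(\sigma)-a_{b,*}$. Jensen's inequality gives $\E_ba_{b,*}^2\le\E f^2$. Also $(\max f_b-\min f_b)^2\le16\Var(f_b)$, so $\sum_\sigma a_{b,\sigma}^2\le128\Var(f_b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Assume that $\rho$ is finite, and put $\alpha=1/\rho$. By Theorem~\ref{thm:fact}, $S^\alpha(U,M)=\sum_jy_j(U)v_j(M)$, with at most $r+1$ nonzero nonnegative terms. Scale them so that $\max y_j=1$. Then $v_j\le n$.

Let $b$ be a uniformly random layout, with matching $M_b$. Given a state $z$, draw $U\in\cC$ with this state by sampling each inactive block independently from its distribution $\nu_\pi$. Let $y_{j,b}(z)$ be the expectation of $y_j(U)$. Only edges between active blocks can lie in $M_b\cap\delta(U)$, so
\[
\sum_{e\in E(G)}\frac{1-\xi_e(z)}2-\alpha=\sum_jv_j(M_b)\,y_{j,b}(z).
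\]
Multiply by $\mu$ and average over $z$. By Lemma~\ref{lem:mu}(a) and~(b),
\begin{equation}\label{eq:neg}
-\alpha=\sum_jv_j(M_b)\,\E_z[\mu\,y_{j,b}].
\end{equation}

Fix $j$. Apply Lemma~\ref{lem:local} to $y_j$ at node $1$, separately for each value of the blocks at the other nodes. This gives nine nonnegative functions of those blocks. Apply the lemma to each of them at node $2$, and so on. The local layouts are independent, so we obtain
\[
y_{j,b}(z)=\sum_\gamma a_{b,\gamma}(z_0)\prod_{v:\,\gamma_v\ne*}\mathbf 1_{\gamma_v}(z_v),\qquad
\E_{b,z_0}\sum_\gamma(k/256)^{|\gamma|}a_{b,\gamma}(z_0)^2\le2^h .
\]
Here $\gamma$ ranges over $(\Sigma\cup\{*\})^{h-1}$, its size $|\gamma|$ counts the entries other than $*$, and $a_{b,\gamma}\ge0$.

By Lemma~\ref{lem:mu}(c), the terms with $|\gamma|\le\beta h/3$ contribute nonnegatively to $\E_z[\mu\,y_{j,b}]$. Each of the at most $9^h$ other terms has $\E a_{b,\gamma}\le2^{h/2}(k/256)^{-\beta h/6}$. By~\eqref{eq:k},
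\[
\E_b\max\{0,-\E_z[\mu\,y_{j,b}]\}\le9^h\,4^h\,2^{h/2}\,128^{-h}\le2^{-h}.
\]
Averaging~\eqref{eq:neg} over $b$ gives $\alpha\le(r+1)\,n\,2^{-h}$. Hence $(r+1)\rho\ge2^h/n=2^{\Omega(n)}$.
\end{proof}

\section{Conclusion.}

No positive weakening of the odd-cut inequalities admits a small extended formulation. This separates general from bipartite matching under the weakest useful requirement on a relaxation, namely that it recognize infeasible instances. The proof uses the link between LPs and monotone computation in the direction opposite to~\cite{BFHS}: it extracts a monotone program from the LP.

Three questions remain. Does Theorem~\ref{thm:main} hold with size $2^{\Omega(n)}$, as Theorems~\ref{thm:span} and~\ref{thm:tradeoff} suggest? Does it hold for semidefinite relaxations? And what is the span program complexity of perfect matching in characteristic two, where odd cuts give no obstruction?

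\end{document}
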